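\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\fn}[1]{[\![#1]\!]}

\begin{document}

\title[Divergence and optimal truncation of the Hilbert expansion]{Divergence and optimal truncation of the Hilbert expansion for the Boltzmann equation near local Maxwellians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hilbert expansion of the nonlinear Boltzmann equation diverges around every smooth non-vacuum compressible Euler flow whose temperature is not uniform in space, however its higher order fluid data are chosen. The result holds in the torus and in the whole space, for hard spheres and for cutoff potentials of exponent $0\le\ga\le1$. Along a subsequence, the $n$-th coefficient grows at least like $c^n(n!)^{(3-\ga)/2}$ in a norm with only a polynomial velocity weight. For analytic periodic flows we prove the matching upper bound over the whole Euler lifespan, and we show that the Chapman--Enskog series diverges with the same Gevrey order at every analytic periodic state of nonconstant temperature. Moreover, after an initial layer, the optimally truncated Hilbert series approximates the Boltzmann solution with local Maxwellian data up to an error $\exp(-c\ep^{-2/(3-\ga)})$, where $\ep$ is the Knudsen number, and this power of $\ep$ is sharp. No smallness of the flow is assumed. The divergence is caused by fast particles which travel from hot to cold regions without colliding.
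\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the compressible Euler scaling, the Boltzmann equation takes the form
\begin{equation}\label{BE}
\pa_tF+v\cdot\na_xF=\frac1\ep Q(F,F).
\end{equation}
Here $F(t,x,v)$ is the density of particles with velocity $v\in\R^3$ at position $x\in\Omega$, where $\Omega=\T^3$ or $\R^3$, and $\ep>0$ is the Knudsen number. We use the symmetrized collision operator $Q(F,G)=Q^+(F,G)-\frac12(F\nu[G]+G\nu[F])$, with
\begin{align*}
Q^+(F,G)(v)&=\frac12\int_{\R^3}\int_{\mathbb S^2}|v-v_*|^\ga\, b\,\big[F(v')G(v_*')+G(v')F(v_*')\big]\,d\sigma dv_*,\\
\nu[G](v)&=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|^\ga\, b\,G(v_*)\,d\sigma dv_*,
\end{align*}
where $v'=\frac12(v+v_*+|v-v_*|\sigma)$, $v_*'=v+v_*-v'$, and $b$ is a function of $\sigma\cdot(v-v_*)/|v-v_*|$. We assume that
\begin{equation}\label{kernel}
0\le\ga\le1,\qquad 0<b_0\le b\le b_1,\qquad\text{and we set}\quad s:=\frac{3-\ga}{2}.
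\end{equation}
Hard spheres correspond to $\ga=1$ and $b$ constant, so that $s=1$.

In 1912 Hilbert \cite{Hi} proposed to derive fluid mechanics from \eqref{BE} by seeking solutions that are power series
\begin{equation}\label{series}
F=M+\ep F_1+\ep^2F_2+\cdots.
\end{equation}
The leading term $M$ is a local Maxwellian whose parameters solve the compressible Euler system, and the other terms are computed recursively. Chapman and Enskog rearranged the series so as to obtain the Navier--Stokes equations and their Burnett corrections; see \cite{Ce}. Two questions come with these constructions. Do the series converge? If they do not, how accurately can they describe the gas?

What is known on the second question is asymptotic validity at a fixed order. Grad \cite{Gr1} formulated the asymptotic theory with its initial layer. Nishida \cite{Ni} and Ukai--Asano \cite{UA} proved the Euler limit for analytic data near a global Maxwellian. Caflisch \cite{Ca} justified the truncated expansion around smooth Euler flows, Lachowicz \cite{La} included the initial layer, and Guo--Jang--Jiang \cite{GJJ} developed an $L^2$--$L^\infty$ approach. Recently Duan and Li \cite{DL} combined Caflisch's decomposition with the macro-micro decomposition of \cite{LYY}, and obtained the limit for non-cutoff kernels and perturbations with polynomial tails that are too large to be reached by \eqref{series}. The Euler limit also underlies the recent work on Riemann solutions \cite{CKK} and on blow-up for very hard potentials \cite{BCG,JSW}. The error bounds available for the Hilbert expansion are fixed powers of $\ep$.

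The first question has been answered for linearized equations and for special solutions or models, and the answers differ. For linearized hard spheres, the hydrodynamic eigenvalues are analytic at small wave numbers, so that the expansion converges for band-limited data \cite{Mc,EP}. Divergence was found for uniform shear flow in the BGK model \cite{SBD}, and for a relativistic expanding flow in the relaxation time approximation \cite{HKSS}. We refer to \cite{GK} for a survey. Divergence has long been expected for the nonlinear Boltzmann equation. To our knowledge it has not been proved for hard spheres, and the growth rate of the coefficients has not been determined.

The aim of this paper is to answer both questions for all non-isothermal flows, with analyticity assumed only for the sharp rates and the Chapman--Enskog series. Roughly stated, we prove the following.
\begin{itemize}
\item If the temperature of $M$ is not uniform in space, then \eqref{series} diverges for every $\ep\ne0$. No choice of the free fluid data in $F_1,F_2,\dots$ can prevent this (Theorem \ref{thm1}).
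\item For analytic flows the exact growth of $F_n$ is $(n!)^s$, up to geometric factors and in the sense of a limit superior. The Chapman--Enskog series has the same Gevrey order $s$ (Theorem \ref{thm2}).
\item Truncation at order about $\ep^{-1/s}$ describes the actual Boltzmann solution with error $\exp(-c\ep^{-1/s})$ as long as the Euler flow is smooth, and only the constant $c$ can be improved (Theorem \ref{thm3}).
\end{itemize}
In particular, a non-isothermal Euler flow is never the limit of a family of Boltzmann solutions that is analytic in $\ep$ at $\ep=0$ in the polynomially weighted norm of Theorem \ref{thm1}.

We end with the origin of our tools. That fast particles can invalidate a local expansion is familiar in plasma physics \cite{GI}. Estimates of $Q$ with pointwise polynomial weights go back to \cite{AEP}, and the gain of a small constant from a high polynomial weight is used in \cite{GMM}. The splitting of the linearized operator in Lemma \ref{leinv} is Caflisch's decomposition in the form used in \cite{DL}. The iteration for lower bounds is that of Pulvirenti--Wennberg \cite{PW} and Mouhot \cite{Mo}, which we run without loss in the temperature. The norms of Section \ref{sec.6} are adapted from those of Boutet de Monvel--Kr\'ee \cite{BK} for analytic symbols. The new points are the use of complex Knudsen numbers to recover the local Gaussian tail of the coefficients, and the confrontation of this tail with positivity.

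The paper is arranged as follows. Section \ref{sec.2} describes the expansions and states the theorems, and Section \ref{sec.3} collects preliminaries. Sections \ref{sec.4} and \ref{sec.5} contain the estimates that lead to divergence. Sections \ref{sec.6} and \ref{sec.7} bound the coefficients and the remainder. The theorems are proved in Section \ref{sec.8}.

\section{Main results}\label{sec.2}

\subsection{Formal solutions and macro-micro decomposition}
Let $I$ be a compact time interval, let $D=\pa_t+v\cdot\na_x$, and let
\[
M(t,x,v)=\frac{\rho}{(2\pi\theta)^{3/2}}\exp\Big(-\frac{|v-u|^2}{2\theta}\Big).
\]
Throughout, $(\rho,u,\theta)(t,x)$ is a $C^1$ solution of the compressible Euler system
\begin{equation}\label{euler}
\int_{\R^3}\psi\,DM\,dv=0,\qquad\psi=(1,v,\tfrac12|v|^2),
\end{equation}
on $I\times\Omega$. It is bounded together with its first derivatives, and $\rho$ and $\theta$ have positive lower bounds. We call the flow \emph{non-isothermal} if $\theta(t,\cdot)$ is nonconstant for some $t\in I$.

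A \emph{formal solution} is a sequence of real functions $F_n$, with $F_n$ and $DF_n$ continuous, such that
\begin{equation}\label{formal}
F_0=M,\qquad DF_{n-1}=\sum_{i+j=n}Q(F_i,F_j),\quad n\ge1.
\end{equation}
We call $\int\psi G\,dv$ the moments of $G$. Let $PG$ be the element of $M\operatorname{span}\psi$ with the same moments as $G$, and put $G^\perp=G-PG$. The linearized operator is
\[
LG=-2Q(M,G)=\nu G-KG,\qquad \nu=\nu[M]\sim\jv^\ga,\qquad KG=2Q^+(M,G)-M\nu[G].
\]
For $G=\sum_{n\ge1}\ep^nF_n$ and $U_n=\int\psi F_n\,dv$, the system \eqref{formal} is equivalent to
\begin{gather}
G^\perp=L^{-1}H^\perp,\qquad H:=-\ep D(M+G)+Q(G,G),\label{micro}\\
\pa_tU_n+\sum_{j=1}^3\pa_{x_j}(A_jU_n)=-\sum_{j=1}^3\pa_{x_j}\int_{\R^3} v_j\psi F_n^\perp\,dv.\label{macro}
\end{gather}
Here $A_j(t,x)$ are the Jacobians of the Euler fluxes, which are symmetrized by the Hessian of the entropy. Thus the only free data of a formal solution are the fluid data $U_n(0)$.

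\subsection{Two choices of fluid data and the Chapman--Enskog series}
Hilbert's own choice is
\begin{equation}\label{Hdata}
U_n(0)=0,\qquad n\ge1.\tag{H}
\end{equation}
The Chapman--Enskog procedure produces differential expressions $F_n^{\rm CE}[U]$ in the fluid fields $U$, with zero moments for $n\geq1$, and formal evolution equations for $U$ along which $\sum\ep^nF_n^{\rm CE}[U]$ solves \eqref{BE}. Solving these equations with $\ep$-independent data $U(0)$ and expanding again in $\ep$ gives a formal solution satisfying \eqref{Hdata}. Hence
\begin{equation}\label{CE}
F_n^{\rm CE}[U(0)]=F_n(0)\quad\text{under \eqref{Hdata}}.
\end{equation}

The second choice, which we call (L), corresponds to the Cauchy data $F(0)=M(0)$. One adds to \eqref{series} an initial layer $Z=\sum_{n\ge1}\ep^nZ_n(\tau,x,v)$, $\tau=t/\ep$, which decays as $\tau\to\infty$ and satisfies
\begin{equation}\label{layer}
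\begin{gathered}
\pa_\tau Z+L|_{t=0}Z=Y,\qquad Z(0)=-G(0),\\
Y:=-\ep v\cdot\na_xZ+2Q\big((M+G)(\ep\tau)-M(0),Z\big)+Q(Z,Z).
\end{gathered}
\end{equation}
Here $(M+G)(\ep\tau)$ is expanded in its Taylor series at $t=0$. At order $n$, the functions $Y_n$ and $F_n^\perp(0)$ are already known. They determine the decaying solution $Z_n$, and then
\begin{equation}\label{Ldata}
U_n(0)=-\sum_{j=1}^3\pa_{x_j}\int_0^\infty\!\!\int_{\R^3}v_j\psi Z_{n-1}\,dvd\tau,\qquad Z_0=0.\tag{L}
\end{equation}

\subsection{Notations}
We write $\jv=(1+|v|^2)^{1/2}$ and
\[
\|G\|_{k,a}=\sup\jv^ke^{a|v|^2}|G|.
\]
The supremum is taken over all the variables on which $G$ depends, and $\|G\|_\infty=\|G\|_{0,0}$. Let $\mathfrak m(a)=\sup_{t,x}\rho^{-1}\int Me^{a|v|^2}dv$. We fix $k_0$ and a small $a_*>0$ such that
\begin{equation}\label{k0}
k_0=2+80\,b_1/b_0,\qquad \mathfrak m(2a_*)\le2,\qquad 8a_*\sup\theta<1.
\end{equation}
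The value of $k_0$ is not optimized. Positive constants $c,C$, including those implicit in $\lesssim$, may depend on the kernel and on the flow, but never on $\ep$ or on the order of the expansion. Solutions of \eqref{BE} are continuous functions which satisfy the equation along characteristics. The residual of a function $f$ is
\[
\CR[f]=\ep Df-Q(f,f).
\]

\subsection{Main theorems}

\begin{theorem}\label{thm1}
Assume \eqref{kernel}, let $\Omega=\T^3$ or $\R^3$, and let the Euler flow be non-isothermal. Then every formal solution \eqref{formal} on $I\times\Omega$ satisfies
\begin{equation}\label{div}
\limsup_{n\to\infty}\Big(\frac{\|F_n\|_{k_0,0}}{(n!)^s}\Big)^{1/n}>0.
\end{equation}
In particular, the series \eqref{series} has radius of convergence zero in this norm.
\end{theorem}

\begin{remark}
Theorem \ref{thm1} requires no analyticity, no smallness and no condition on $U_n(0)$. The norm has only a polynomial weight, so the divergence is not produced by a Gaussian weight that is too strong.
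\end{remark}

In the next two theorems $\Omega=\T^3$, and the flow is real analytic in a neighborhood of $[0,T]\times\T^3$. For analytic initial data this holds for every $T$ smaller than the lifespan of the smooth solution \cite{AM}.

\begin{theorem}\label{thm2}
Assume \eqref{kernel}, and let the flow be analytic.

{\rm(i)} Under \eqref{Hdata} or \eqref{Ldata}, one has $\|F_n\|_{k_0,a_*}\le C^{n+1}(n!)^s$ on $[0,T]\times\T^3$. If the flow is non-isothermal, then
\[
0<\limsup_{n\to\infty}\Big(\frac{\|F_n\|_{L^1([0,T]\times\T^3\times\R^3)}}{(n!)^s}\Big)^{1/n}<\infty.
\]

{\rm(ii)} For every analytic state $U$ on $\T^3$ with positive density and positive, nonconstant temperature, the Chapman--Enskog coefficients satisfy
\[
\limsup_{n\to\infty}\frac{\log\|F_n^{\rm CE}[U]\|_{L^1(\T^3\times\R^3)}}{n\log n}=s.
\]
\end{theorem}

\begin{theorem}\label{thm3}
Assume \eqref{kernel}, let the flow be analytic, and let $F_n$ be given by \eqref{Ldata}. There are $c,C>0$ such that, for all small $\ep$, equation \eqref{BE} has a solution $F^\ep\ge0$ on $[0,T]$ with $F^\ep(0)=M(0)$, and
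\begin{equation}\label{upper}
\Big\|F^\ep(t)-\sum_{n\le c\ep^{-1/s}}\ep^nF_n(t)\Big\|_{k_0,a_*/2}\le C\exp(-C^{-1}\ep^{-1/s})+C\ep e^{-t/(C\ep)},\qquad 0\le t\le T.
\end{equation}
Conversely, let $t\in(0,T]$ be such that $\theta(t,\cdot)$ is nonconstant. For every $\ell>0$ there is $C_\ell$ such that, for all small $\ep$,
\begin{equation}\label{lower}
\min_{N\le\ell\ep^{-1/s}}\Big\|F^\ep(t)-\sum_{n\le N}\ep^nF_n(t)\Big\|_\infty\ge\exp(-C_\ell\,\ep^{-1/s}).
\end{equation}
\end{theorem}

\begin{remark}
For hard spheres the optimal order of truncation is proportional to $1/\ep$, and the error lies between $e^{-C/\ep}$ and $e^{-c/\ep}$. The proof of \eqref{lower} applies to any family of solutions with $\|F^\ep-M\|_{k_0,0}\to0$. So no better preparation of the data can remove the error.
\end{remark}

\begin{remark}
Some hypothesis on the flow is necessary, since a constant Maxwellian is a convergent formal solution. We do not decide the case of nonconstant flows with spatially uniform temperature, and we do not treat non-cutoff kernels. Our divergence statements concern the distribution function. We make no claim that the series of each individual moment diverges.
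\end{remark}

\subsection{Strategies of the proof}
A lower bound on $F_n$ cannot easily be read from \eqref{formal}, because the recursion has no sign and contains infinitely many free functions. We argue indirectly. A particle of speed $|v|$ crosses a fixed distance without collision with probability at least $\exp(-C|v|^{\ga-1}/\ep)$. When $|v|^2\gg\ep^{-1/s}$, this loss is small compared with the ratio of the Maxwellians at a hot and at a cold point. A positive solution must therefore carry, at the cold point, a tail with the hot temperature. On the other hand, the coefficients $F_n$ only know the local temperature. If they grew more slowly than $(c^n(n!)^s)$ for every $c>0$, the partial sums would be accurate enough to see the hot tail while still having the cold one.

There are two difficulties. First, the cold tail is needed with bounds that are uniform in $n$, and we have no control of the derivatives of $F_n$. We use the fact that a partial sum is a polynomial in $\ep$ which almost solves \eqref{BE} for \emph{complex} $\ep$. Away from the imaginary axis the equation is damped either forward or backward in time, and this localizes the tail. Subharmonicity in $\ep$ takes care of the remaining directions. Second, partial sums need not be positive. Their negative part lives at large velocities, where it is damped at a rate that beats any prescribed multiple of $\ep^{-1/s}$.

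For the upper bounds, each step of \eqref{micro} costs one derivative and a factor $\jv^{1-\ga}$, which accounts for $n!\,(n!)^{(1-\ga)/2}$. The additional derivative in \eqref{macro} is absorbed by a shrinking radius of analyticity. In the remainder estimate, the weight $M+\ep e^{-a|v|^2}$ handles temperature variations of any size. It costs a factor $\exp(C|\log\ep|^{3/2})$, which is harmless against an exponentially small residual.

\section{Preliminaries}\label{sec.3}

Call a function $\omega:[0,\infty)\to[0,\infty)$ \emph{$a$-admissible} if it is nondecreasing, $\omega(E)/E$ is nonincreasing, and $\omega(E)\le aE$. Such a function is subadditive, so that
\begin{equation}\label{subadd}
\omega(|v|^2)\le\omega(|v'|^2)+\omega(|v_*'|^2).
\end{equation}

\begin{lemma}\label{legain}
Let $k\ge6$ and $0\le a<\inf 1/(2\theta)$. There are $C$ and $R$ such that, for every $a$-admissible $\omega$ and $W=\jv^ke^{\omega(|v|^2)}$,
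\begin{align}
W|Q^+(F,G)|+W|F\nu[G]|&\le C\jv^\ga\|WF\|_\infty\|WG\|_\infty,\label{bil}\\
W\big(2Q^+(M,|G|)+M\nu[|G|]\big)&\le\frac{5b_1\mathfrak m(a)}{b_0(k-2)}\,\nu\,\|WG\|_\infty\qquad\text{for }|v|\ge R.\label{small}
\end{align}
The same holds on a subset of $I\times\Omega$, with $\inf$ and $\mathfrak m$ taken over that subset. Moreover, for all large $R$,
\begin{equation}\label{spread}
Q^+(\mathbf 1_{|v|\le R},\mathbf 1_{|v|\le R})(v)\ge cR^{-2}\qquad\text{if }R^2\le|v|^2\le2R(R-1).
\end{equation}
\end{lemma}

\begin{proof}
For $F,G\ge0$, Carleman's representation gives $b_0\mathcal C\le Q^+\le b_1\mathcal C$, where
\[
\mathcal C(F,G)(v)=4\int_{\R^3}\frac{F(v')}{|v-v'|}\int_{\Pi}G(w)|v'-w|^{\ga-1}dw\,dv',\qquad\Pi=\{w:(w-v)\perp(v'-v)\}.
\]
The form $\mathcal C$ is symmetric, and $|v'-w|\ge|v-v'|$ on $\Pi$.

By \eqref{subadd} it suffices to prove \eqref{bil} for $\omega=0$. The loss term is clear. In the gain term we may assume $|w|\ge|v|/\sqrt2$ by symmetry. The integral of $\langle w\rangle^{-k}$ over this part of $\Pi$ is $O(\jv^{2-k})$, and $\int\langle v'\rangle^{-k}|v-v'|^{\ga-2}dv'\lesssim\jv^{\ga-2}$. This proves \eqref{bil}.

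Again by \eqref{subadd},
\[
WQ^+(M,|G|)\le\jv^kQ^+(Me^{a|\cdot|^2},\langle\cdot\rangle^{-k})\,\|WG\|_\infty.
\]
We have $\int_\Pi\langle w\rangle^{-k}dw=2\pi\langle h\rangle^{2-k}/(k-2)$, where $h=\operatorname{dist}(0,\Pi)\ge|v|-2|v'|$. The region $|v'|\ge|v|^{1/2}$ contributes $O(e^{-c|v|})$. Hence, as $|v|\to\infty$,
\[
\jv^kQ^+(Me^{a|\cdot|^2},\langle\cdot\rangle^{-k})\le\Big(\frac{8\pi b_1\rho\,\mathfrak m(a)}{k-2}+o(1)\Big)\jv^\ga.
\]
Since $\nu\ge(4\pi b_0\rho+o(1))\jv^\ga$ and $WM\to0$, we obtain \eqref{small}.

For \eqref{spread}, take a unit vector $e\perp v$. The points $v_\pm=\frac12(v\pm|v|e)$ have norm at most $R-\frac12$, and $v_-\in\Pi$ when $v'=v_+$. If $v'$ stays in a small fixed ball around $v_+$, then $\Pi$ passes within distance $\frac14$ of $v_-$. So a set of pairs $(v',w)$ of measure at least $c$ contributes, and on it the kernel is at least $cR^{\ga-2}$.
\end{proof}

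By \eqref{k0}, the constant in \eqref{small} is at most $1/8$ if $k=k_0$ and $a\le2a_*$.

We recall the classical properties of $L$; see \cite{Gr2,Ca,CIP} and \cite[Lemma 3]{Guo}. They are uniform in $(t,x)$ by scaling and translation.

\begin{lemma}\label{legrad}
The operator $M^{-1/2}LM^{1/2}$ is self-adjoint on $L^2_v$. Its null space is $\sqrt M\operatorname{span}\psi$, and on the orthogonal complement its quadratic form is at least $c\int\nu g^2dv$. In the variable $\xi=(v-u)/\sqrt\theta$, the operator $M^{-1/2}KM^{1/2}$ has a kernel satisfying
\[
|\mathsf k(\xi,\xi')|\lesssim\big(|\xi-\xi'|+|\xi-\xi'|^{-1}\big)\exp\Big(-\frac{|\xi-\xi'|^2}{8}-\frac{(|\xi|^2-|\xi'|^2)^2}{8|\xi-\xi'|^2}\Big).
\]
Consequently, for $0\le q<1$ and any $C_0$, the kernel $\mathsf k_q=|\mathsf k|\exp(\frac q4\big||\xi|^2-|\xi'|^2\big|+C_0|\xi-\xi'|)$ obeys
\begin{equation}\label{kq}
\mathsf k_q\lesssim|\xi-\xi'|^{-1}e^{-c|\xi-\xi'|^2},\qquad\int\mathsf k_q\,d\xi'\lesssim\langle\xi\rangle^{-1}.
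\end{equation}
On functions with zero moments, $L^{-1}$ is bounded and $e^{-\tau L}$ decays exponentially in the norm $\|\jv^2M^{-1/2}G\|_\infty$.
\end{lemma}

Let $X_a$ be the space of functions of $v$ with norm $\|G\|_{k_0,a}+\|\na_vG\|_{k_0,a}$, and let $X_a^\ga=\jv^\ga X_a$. Since $Q$ commutes with translations in $v$, \eqref{bil} shows that $Q:X_a\times X_a\to X_a^\ga$ is bounded.

\begin{lemma}\label{leinv}
The following hold uniformly in $a\in[0,2a_*]$ and in $(t,x)$.

{\rm(i)} $L+P:X_a\to X_a^\ga$ is an isomorphism.

{\rm(ii)} There is $c_0>0$ with the following property. Let $\varpi(0)=1$ and $c_0/2\le\varpi'/\varpi\le c_0$, and let $Z^0$ have zero moments. Then the decaying solution of $\pa_\tau Z+LZ=Y$, $Z^\perp(0)=Z^0$, satisfies
\[
\sup_{\tau\ge0}\varpi\|Z\|_{X_a}\lesssim\|Z^0\|_{X_a}+\sup_{\tau\ge0}\varpi\|Y\|_{X_a^\ga}.
\]

If the flow is analytic, both solution operators extend holomorphically in $(t,x)$ to a fixed complex neighborhood, with uniform bounds.
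\end{lemma}

\begin{proof}
We first omit $\na_v$ from the norms. Write $L=L_D-L_B$ with $L_B=\mathbf 1_{|v|\le R}K$. By \eqref{small}, $L_D=\nu-\mathbf 1_{|v|>R}K$ is invertible by a Neumann series.

Let $H$ have zero moments, and put $G_1=L_D^{-1}H$. The function $H-LG_1=L_BG_1$ is bounded, is compactly supported and has zero moments. Lemma \ref{legrad} gives $G_2$ with $LG_2=L_BG_1$ and $|G_2|\lesssim\sqrt M\lesssim\jv^{-k_0}e^{-2a_*|v|^2}$. Then $(G_1+G_2)^\perp$ solves $LG=H$, which proves surjectivity. If $LG=0$, then $G=L_D^{-1}L_BG$. For large $R$, the Neumann series converges also in a weight $\jv^ke^{a'|v|^2}$ with $1/(4\theta)<a'<1/(2\theta)$ and $k$ large. Thus $G/\sqrt M\in L^2$ and $G=PG$. This proves injectivity.

In (ii) we have $PZ=-\int_\tau^\infty PY$, so we may assume $PY=0$. Write $Z=Z_1+Z_2$, where
\[
\pa_\tau Z_1+L_DZ_1=Y,\quad Z_1(0)=Z^0;\qquad\pa_\tau Z_2+LZ_2=L_BZ_1,\quad Z_2(0)=0.
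\]
Duhamel's formula and \eqref{small} bound $Z_1$. Lemma \ref{legrad} bounds $Z_2^\perp$, and $PZ_2=-PZ_1$.

To recover $\na_v$, let $\delta_h$ be a difference quotient in $v$. Then
\[
L\delta_hG=\delta_hLG+2Q(\delta_hM,G(\cdot+h)).
\]
Translations are bounded for the polynomial weight, and $\delta_h$ preserves zero moments. So the estimates with $a=0$ give $\|\na_vG\|_{k_0,0}<\infty$, and the estimates with weight $a$ then apply to the differentiated equation. The same argument applies to $Z$. Finally, $L$ and $P$ depend holomorphically on $(\rho,u,\theta)$ in operator norm, so the last assertion follows from a Neumann series.
\end{proof}

\begin{lemma}\label{letrunc}
Let a formal solution satisfy $\|F_n\|_{k,a}\le C_0A^n(n!)^s$ on a subset of $I\times\Omega$, where $k\ge6$. For small $\ep\in\mathbb C\setminus\{0\}$, let $N=\lfloor(eA|\ep|)^{-1/s}\rfloor$ and $f=\sum_{n\le N}\ep^nF_n$. Then, on this subset,
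\[
\|f-M\|_{k,a}\lesssim|\ep|,\qquad\|\jv^{-\ga}\CR[f]\|_{k,a}\lesssim e^{-N/2}.
\]
\end{lemma}

\begin{proof}
For $n\le N$ we have $A|\ep|n^s\le e^{-1}$, hence $|\ep|^n\|F_n\|_{k,a}\lesssim|\ep|n^se^{-n}$ for $1\le n\le N$. By \eqref{formal},
\[
\CR[f]=\ep^{N+1}\sum_{i+j=N+1}Q(F_i,F_j)-\sum_{i,j\le N<i+j}\ep^{i+j}Q(F_i,F_j).
\]
There are $O(N^2)$ terms, and by \eqref{bil} each has norm $O(e^{-N})$.
\end{proof}

\section{Estimates on velocity tails for complex Knudsen numbers}\label{sec.4}

In this section we show that a Gevrey bound with a polynomial weight implies a Gevrey bound with the Gaussian weight of the local temperature. No derivative of $F_n$ is estimated.

\begin{proposition}\label{prtail}
Let a formal solution satisfy $\|F_n\|_{k_0,0}\le C^{n+1}(n!)^s$ on $I\times\Omega$. Let $t_*$ be interior to $I$, let $x_*\in\Omega$, and let $\bar a<1/(2\theta(t_*,x_*))$. Then there is $A_1$ such that
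\begin{equation}\label{tail}
|F_n(t_*,x_*,v)|\le A_1^{n+1}(n!)^se^{-\bar a|v|^2}\qquad\text{for all }n,v.
\end{equation}
\end{proposition}

\begin{proof}
We apply one argument twice. Suppose that $\|F_n\|_{k,a_0}\le C^{n+1}(n!)^s$ on a closed cylinder $\mathcal Q$ around $(t_*,x_*)$. Let $0\le\chi\le1$ be a Lipschitz function that vanishes on $\pa\mathcal Q$ and equals $1$ near $(t_*,x_*)$. We consider two cases.
\begin{itemize}
\item[(A)] $\mathcal Q=I\times\Omega$, $\chi=\chi(t)$, $a_0=0$, $a=a_*$, $k=k_0$ and $\delta=1/2$.
\item[(B)] $\mathcal Q$ is bounded, $0<a_0<a<\inf_{\mathcal Q}1/(2\theta)$, $\delta\in(0,1/2]$, and $k$ is so large that the constant in \eqref{small} is at most $\delta/4$.
\end{itemize}
In case (A) that constant is also at most $\delta/4$. We claim that, on $\{\chi=1\}$,
\begin{equation}\label{claim}
|F_n|\le C^{n+1}(n!)^se^{-a'|v|^2}\qquad\text{for each }a'<(1-\tfrac53\delta)a,
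\end{equation}
with $C$ depending on $a'$. Case (A) then gives a bound with a small Gaussian weight, and hence the hypothesis of (B) for every $k$ and some $a_0>0$. Case (B), with $\mathcal Q$ and $\delta$ small and $a$ close to $1/(2\theta(t_*,x_*))$, gives \eqref{tail}.

\smallskip
\emph{Step 1: directions away from the imaginary axis.} Let $|\ep|=r$ be small, with $|\operatorname{Re}\ep|\ge\delta r$. Take $f$ and $N$ from Lemma \ref{letrunc}, and put $\Theta=c_1r^{-1/s}$, where $c_1$ is so small that $\Theta\le N/4$. For $\lambda\in[0,1]$ define
\[
\omega_\lambda=\min\big\{a|v|^2,\ \max\{a_0|v|^2,\lambda\Theta\chi\}\big\},\qquad W_\lambda=\jv^ke^{\omega_\lambda}.
\]
As a function of $|v|^2$, $\omega_\lambda$ is $a$-admissible. It is at most $a_0|v|^2+\Theta$, and it equals $a_0|v|^2$ when $\lambda\chi=0$. In case (A), $|D\omega_\lambda|\lesssim\Theta$. In case (B), $D\omega_\lambda$ vanishes unless $a_0|v|^2\le\Theta$, and there $|D\omega_\lambda|\lesssim\Theta\jv\lesssim\Theta^{1+(1-\ga)/2}\jv^\ga$. So in both cases, for $c_1$ small,
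\begin{equation}\label{Dw}
|D\omega_\lambda|\le C\Theta^s\nu\le\frac{\delta\nu}{2r}.
\end{equation}

The function $g=f-M$ solves
\[
\ep Dg+\nu g=J,\qquad J:=Kg+Q(g,g)-\ep DM+\CR[f].
\]
Let $y(\lambda)=\|W_\lambda g\|_\infty$ on $\mathcal Q$. This is a finite continuous function of $\lambda$, and $y(0)\lesssim r$. By Lemma \ref{letrunc}, $W_\lambda|g|\lesssim r$ for $|v|\le R$ and on $\pa\mathcal Q$. For $|v|>R$, Lemmas \ref{legain} and \ref{letrunc} give
\[
W_\lambda|J|\le\nu\Big(\frac\delta4y+Cy^2+Cr\Big),
\]
since $e^{\Theta-N/2}\lesssim r$. Integrate along the characteristic starting from $\pa\mathcal Q$, forward in time if $\operatorname{Re}\ep>0$ and backward in time if $\operatorname{Re}\ep<0$. In this direction, by \eqref{Dw}, the derivative of $W_\lambda|g|$ is at most
\[
-\frac{\delta\nu}{2r}W_\lambda|g|+\frac1rW_\lambda|J|.
\]
Hence $y\le\frac12y+Cy^2+Cr$. By continuity in $\lambda$ we obtain $y(1)\lesssim r$. Therefore, on $\{\chi=1\}$,
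\begin{equation}\label{good}
|f|\le C\exp\big(-\min\{a|v|^2,\Theta\}\big).
\end{equation}

\smallskip
\emph{Step 2: all directions.} Fix $r$, and thus $N$, and fix $(t,x,v)$ with $\chi=1$. Then $f$ is a polynomial in $\ep$, and $|f|\le C$ on the whole circle $|\ep|=r$. The bound \eqref{good} holds outside arcs of normalized length $\frac2\pi\arcsin\delta\le\delta$. For $|\ep|\le r/4$ the Poisson kernel is at most $5/3$. Since $\log|f|$ is subharmonic,
\[
|f|\le C\exp\big(-(1-\tfrac53\delta)\min\{a|v|^2,\Theta\}\big)\qquad\text{for }|\ep|\le r/4.
\]
Given $n$ and $v$, choose $r$ so that $\Theta=\Theta_0+n+a|v|^2$, with $\Theta_0$ a large constant. Then $n\le N$, and Cauchy's estimate gives
\[
|F_n|\le C(4c_1^{-s})^n\Theta^{sn}e^{-(1-\frac53\delta)a|v|^2}.
\]
For any $\eta>0$ we have $\Theta^{sn}\le C_\eta^n(n!)^se^{\eta\Theta}$. This proves \eqref{claim}.
\end{proof}

\section{Estimates on lower bounds}\label{sec.5}

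In this section $\ep>0$ is real and $\Phi=\ep^{-1/s}$. We write $f^\pm=\max\{\pm f,0\}$.

\begin{lemma}\label{lepos}
Let $t_0<t_1<t_2$, and let $f=f^\ep$ be real functions on $[t_0,t_2]\times\Omega\times\R^3$ with $\|f-M\|_{k_0,0}\to0$ as $\ep\to0$.

{\rm(i)} If $\|\jv^{-\ga}\CR[f]\|_{k_0,0}\lesssim e^{-p\Phi}$ for some fixed $p>0$, then $\|f^-\|_{k_0,0}\lesssim e^{-p\Phi}$ on $[t_1,t_2]$ for small $\ep$.

{\rm(ii)} If $\CR[f]=0$ and $f(t_0)\ge0$, then $f\ge0$ for small $\ep$.
\end{lemma}

\begin{proof}
Fix a large $R$. For small $\ep$, $f^-$ vanishes on $|v|\le R$. Along characteristics,
\[
\ep Df^-+\nu[f]f^-\le2Q^+(f^+,f^-)+|\CR[f]|,
\]
where $\nu[f]=(1+o(1))\nu$ and $f^+\le M+|f-M|$. Let $\phi(t)$ increase linearly from $0$ to $p\Phi$ on $[t_0,t_1]$, and be constant afterwards. Then $\ep\phi'\le\nu/8$ on $|v|\ge R$. Indeed, $\ep\Phi\to0$ if $\ga<1$, while for $\ga=1$ we have $\ep\Phi=1$ and may take $R$ large. By Lemma \ref{legain}, $y=\|e^\phi f^-\|_{k_0,0}$ satisfies
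\[
y\le\|f^-(t_0)\|_{k_0,0}+\tfrac14y+C\|e^\phi\jv^{-\ga}\CR[f]\|_{k_0,0}.
\]
This proves (i). Taking $\phi=0$ proves (ii).
\end{proof}

The next proposition shows that the hot tail reaches every point of the gas.

\begin{proposition}\label{prhot}
Let $t_*\in I$, $x_h,x_c\in\Omega$, $x_h\ne x_c$, and $\alpha>1/(2\theta(t_*,x_h))$. There is $B_0$ with the following property. Let $B\ge B_0$, let $[t_*-\tau,t_*]\subset I$ with $\tau>0$, and let $f=f^\ep$ be real functions on this time interval such that
\[
\|f-M\|_{k_0,0}\to0,\qquad\|\jv^{-\ga}\CR[f]\|_{k_0,0}\lesssim e^{-3\alpha B\Phi}.
\]
Then, for all small $\ep$, there is $v$ with
\begin{equation}\label{hot}
B\Phi\le|v|^2\le2B\Phi,\qquad f(t_*,x_c,v)\ge e^{-\alpha|v|^2}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $\Lambda$, depending only on the flow and the kernel, such that $0\le\nu[f]\le\Lambda\jv^\ga$ for small $\ep$. By Lemma \ref{lepos} and \eqref{bil}, on $[t_*-\tau/2,t_*]$ the function $\tilde f=f+Ce^{-3\alpha B\Phi}$ satisfies, for $C$ large,
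\begin{equation}\label{super}
\tilde f\ge0,\qquad\ep D\tilde f+\Lambda\jv^\ga\tilde f\ge Q^+(f^+,f^+).
\end{equation}

\smallskip
\emph{Step 1: the tail at the hot point.} Choose $1/(2\theta(t_*,x_h))<\alpha_0<\alpha_1<\alpha$. There is $d\in(0,\tau/2)$ such that, for every large $R_0$, we have $M\ge2e^{-\alpha_0R_0^2}$ on $\mathcal U_0\times\{|v|\le R_0\}$. Here
\[
\mathcal U_j=\{0\le t_*-t\le d-j\ep,\ |x-x_h|\le d-j\ep\}.
\]
Define
\[
q_0=e^{-\alpha_0R_0^2},\qquad R_{j+1}^2=2R_j(R_j-1),\qquad q_{j+1}=R_j^{-4}q_j^2.
\]
The numbers $z_j=-R_j^{-2}\log q_j$ satisfy $z_{j+1}=(z_j+2R_j^{-2}\log R_j)/(1-R_j^{-1})$. Since $R_j$ grows geometrically, we can fix $R_0$ so large that $z_j\le\alpha_1$ for all $j$.

We claim that $f\ge q_j$ on $\mathcal U_j\times\{|v|\le R_j\}$ as long as $R_j^2\le2B\Phi$. For small $\ep$ this is true for $j=0$. Assume it for $j$, and let $(t,x)\in\mathcal U_{j+1}$ and $R_j\le|v|\le R_{j+1}$. Integrate \eqref{super} over the preceding time interval of length $\ep/R_{j+1}$. The characteristic stays in $\mathcal U_j$, and the damping factor is bounded below. By \eqref{spread},
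\[
\tilde f(t,x,v)\ge cR_j^{-3}q_j^2\ge2q_{j+1},
\]
if $R_0$ is large. Since $q_{j+1}\ge e^{-2\alpha B\Phi}\gg\tilde f-f$, the claim follows for $j+1$.

Let $j$ be the first index with $R_j^2\ge B\Phi$. Then $R_j^2\le2B\Phi$ and $j\lesssim|\log\ep|$.

\smallskip
\emph{Step 2: free flight.} Take $v$ with $|v|=R_j$ pointing from $x_h$ to $x_c$. The flight takes the time $|x_c-x_h|/|v|\to0$, so the characteristic that ends at $(t_*,x_c)$ starts from $x_h$ within $\mathcal U_j$. By \eqref{super},
\[
\tilde f(t_*,x_c,v)\ge\exp\big(-\alpha_1|v|^2-2\Lambda|x_c-x_h|\,|v|^{\ga-1}/\ep\big).
\]
Now $1/\ep=\Phi^s\le B^{-s}|v|^{2s}$ and $\ga-1+2s=2$. Thus \eqref{hot} holds for small $\ep$ as soon as $\alpha_1+2\Lambda|x_c-x_h|B_0^{-s}<\alpha$.
\end{proof}

\begin{proposition}\label{prdiv}
Let a formal solution satisfy \eqref{tail} at a point $(t_*,x_c)$, with $\bar a>1/(2\theta(t_*,x_h))$ for some $x_h\neq x_c$. Then there is $\eta_0>0$ such that, for every $\tau>0$ with $[t_*-\tau,t_*]\subset I$,
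\[
\limsup_{n\to\infty}\Big(\sup_{t_*-\tau\le t\le t_*}\frac{\|F_n(t)\|_{k_0,0}}{(n!)^s}\Big)^{1/n}\ge\eta_0.
\]
\end{proposition}

\begin{proof}
Fix $\alpha$ and $\kappa\in(0,1)$ with $1/(2\theta(t_*,x_h))<\alpha<(1-\kappa)\bar a$, and take $B=B_0$ from Proposition \ref{prhot}. Choose $\eta_0>0$ so small that $A=\max\{\eta_0,\eta_0^\kappa A_1^{1-\kappa}\}$ satisfies $(eA)^{-1/s}\ge6\alpha B$. None of these choices depends on $\tau$.

Suppose that the conclusion fails for some $\tau$. Then $\|F_n\|_{k_0,0}\le C\eta_0^n(n!)^s$ on $[t_*-\tau,t_*]$. Interpolation with \eqref{tail} gives
\[
|F_n(t_*,x_c,v)|\le CA^n(n!)^se^{-(1-\kappa)\bar a|v|^2}.
\]
Let $f$ be the partial sum of Lemma \ref{letrunc} for this $A$. It satisfies the hypotheses of Proposition \ref{prhot}, and also $|f(t_*,x_c,v)|\le Ce^{-(1-\kappa)\bar a|v|^2}$. This contradicts \eqref{hot} as $\ep\to0$.
\end{proof}

\section{Estimates on the Hilbert coefficients}\label{sec.6}

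From now on $\Omega=\T^3$, and the flow is analytic near $I\times\T^3$, where $I=[-t_0,T+t_0]$ and $t_0>0$. By Lemma \ref{leinv} and linear hyperbolic theory, the recursions of Section \ref{sec.2} define functions $F_n$ and $Z_n$ which are smooth in $(t,x)$ and $x$ respectively, with values in $X_a$ for every $a<2a_*$.

\begin{proposition}\label{prgev}
Under \eqref{Hdata} or \eqref{Ldata}, there is $C$ such that for all $n$ and $\alpha$,
\begin{equation}\label{gevF}
\sup_{I\times\T^3}\|\pa_{t,x}^\alpha F_n\|_{X_{a_*}}\le C^{n+|\alpha|+1}(n!)^s|\alpha|!.
\end{equation}
Under \eqref{Ldata} one also has
\begin{equation}\label{gevZ}
\sup_{\T^3}\|\pa_x^\alpha Z_n(\tau)\|_{X_{a_*}}\le C^{n+|\alpha|+1}(n!)^s|\alpha|!\,e^{-c_0\tau/2}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the norms.} Fix integers $N\ge1$ and $N'\geq 2N$. Let $\kappa,\beta_0,r_0$ be small and $\lambda$ be large, all independent of $N$ and $N'$. Set
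\[
a_n=a_*\Big(2-\frac nN\Big),\qquad\beta=\beta_0N^{-(1-\ga)/2},\qquad r=r_0e^{-\lambda|t|},\qquad w(n,\alpha)=\frac{\beta^nr^{n+|\alpha|}}{(n+|\alpha|)!}.
\]
For $\alpha\in\mathbb N^4$, write $\tilde\pa^\alpha=(\kappa\pa_t)^{\alpha_0}\pa_x^{\alpha'}$. For $i=0,1$ define the finite sums
\[
\fn G_i(t)=\sum_{1\le n\le N,\ 2n+|\alpha|\le N'}(n+|\alpha|)^i\,w(n,\alpha)\,\|\tilde\pa^\alpha F_n(t)\|_{H^2(\T^3;X_{a_n})}.
\]
We use the same notation for other series, with $X_{a_n}^\ga$ in place of $X_{a_n}$ for $H$, and with $\R^5$ for $U=\sum\ep^nU_n$. Let $\mathcal E_i$ be the part of $\fn U_i$ with $\alpha_0=0$, computed with the equivalent $H^2$ norm given by the symmetrizer of \eqref{macro}.

We use three facts. First, for $\mu\le\alpha$ and $0\le j\le n$,
\begin{equation}\label{binom}
\binom nj\binom\alpha\mu w(n,\alpha)\le w(j,\mu)\,w(n-j,\alpha-\mu),
\end{equation}
because the product of the two binomials is at most $\binom{n+|\alpha|}{j+|\mu|}$. Hence $\fn{Q(G,G)}_i\lesssim\fn G_0\fn G_i$. For the same reason, if $r_0$ is small, multiplication by a fixed operator-valued analytic function of $(t,x)$ is bounded for $\fn\cdot_i$. Second, one more derivative costs
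\begin{equation}\label{shift}
w(n,\alpha)=r^{-1}(n+|\alpha|+1)\,w(n,\alpha+e_j),\qquad\text{while}\quad w(n,\alpha)=\beta\, w(n-1,\alpha+e_j).
\end{equation}
Third,
\begin{equation}\label{vloss}
\|v_jF\|_{X_{a_n}^\ga}\lesssim N^{(1-\ga)/2}\|F\|_{X_{a_{n-1}}}.
\end{equation}

\smallskip
\emph{Step 2: the microscopic part.} By \eqref{micro} and \eqref{binom}--\eqref{vloss},
\begin{align}
\fn H_i&\lesssim\beta_0\kappa^{-1}(1+\fn G_i)+\fn G_0\fn G_i,\label{H0}\\
r\fn{\na_xH}_0&\lesssim\beta_0\kappa^{-1}(1+\fn G_1)+\fn G_0\fn G_1.\label{H1}
\end{align}
All indices on the right of \eqref{H1} stay in the range of summation. Indeed, the transport term has order $n-1$ and $|\alpha|+2$ derivatives, and each factor of the quadratic term has order at most $n-1$ and at most $|\alpha|+1$ derivatives. By Lemma \ref{leinv},
\[
\fn{G^\perp}_i\lesssim\fn H_i,\qquad\fn{\na_xG^\perp}_0\lesssim\fn{\na_xH}_0+\fn H_0.
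\]
The conservation law $\pa_tU_n=-\sum_j\pa_{x_j}\int v_j\psi F_n\,dv$ converts one time derivative into a space derivative, so $\fn U_i\lesssim\mathcal E_i+\kappa\fn G_i$. Also $\fn G_i\lesssim\fn U_i+\fn{G^\perp}_i$. We now fix $\kappa$ small. If $\beta_0$ and $\fn G_0$ are small, we conclude that
\begin{equation}\label{GE}
\fn G_i\lesssim\mathcal E_i+\beta_0,\qquad i=0,1.
\end{equation}

\smallskip
\emph{Step 3: the macroscopic part.} Apply $\pa_x^\alpha$ to \eqref{macro} and use the $H^2$ energy estimate. The commutator consists of the terms
\[
\binom{\alpha+e_j}{\mu}\,\pa^\mu A_j\,\pa^{\alpha+e_j-\mu}U_n,\qquad\mu\ne0.
\]
With $\bar\alpha=\alpha+e_j-\mu$, \eqref{binom} and \eqref{shift} give
\[
\binom{\alpha+e_j}{\mu}w(n,\alpha)\le\frac{(1+|\mu|)r^{|\mu|-1}}{|\mu|!}\,(n+|\bar\alpha|)\,w(n,\bar\alpha).
\]
Since $A_j$ is analytic, the commutators contribute at most $C\mathcal E_1$, with $C$ independent of $r\le r_0$. The derivative of the weights contributes $-\lambda\mathcal E_1$. So for $t\geq0$,
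\[
\frac{d}{dt}\mathcal E_0\le(C_1-\lambda)\mathcal E_1+Cr^{-1}\big(\beta_0(1+\fn G_1)+\fn G_0\fn G_1\big),
\]
and the same holds for $-d/dt$ when $t\le0$. Fix $\lambda=C_1+1$. Then $r$ has a positive lower bound on $I$. By \eqref{GE} there is $c_1>0$, independent of $N$ and $N'$, such that
\begin{equation}\label{boot}
\beta_0\le c_1,\quad\sup_I\fn G_0\le c_1\qquad\Longrightarrow\qquad\sup_I\fn G_0\lesssim\mathcal E_0(0)+\beta_0.
\end{equation}
Under \eqref{Hdata} we have $\mathcal E_0(0)=0$. The quantity $\sup_I\fn G_0$ is continuous in $\beta_0$ and vanishes at $\beta_0=0$. So $\sup_I\fn G_0\le c_1$ for one value $\beta_0>0$ that is independent of $N$ and $N'$.

\smallskip
\emph{Step 4: the initial layer.} Under \eqref{Ldata}, let
\[
E_n(z)=\sum_{l\le n}\frac{z^l}{l!},\qquad\varpi_n(\tau)=\frac{e^{c_0\tau}}{E_n(c_0\tau/2)}.
\]
These weights satisfy the hypothesis of Lemma \ref{leinv}(ii), and $e^{c_0\tau/2}\le\varpi_n\le\varpi_{n-1}\le e^{c_0\tau}$. Define $\fn Z$ and $\fn Y$ like $\fn G_0(0)$ and $\fn H_0(0)$, using only space derivatives, and with the norm $\sup_\tau\varpi_n\|\cdot\|$ in place of the velocity norm. Lemma \ref{leinv} gives $\fn Z\lesssim\fn G_0(0)+\fn Y$.

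In $Y$, the transport term is bounded by $C\beta_0\fn Z$. Since $\varpi_{i+j}\le\varpi_i\varpi_j$, the term $Q(Z,Z)$ is bounded by $C\fn Z^2$. The remaining terms of $Y_n$ are
\[
\frac{2\tau^j}{j!}Q\big(\pa_t^jF_m(0),Z_i\big),\qquad m+j+i=n,\quad m+j\ge1,\quad i\ge1.
\]
From $z^jE_i(z)/j!\le\binom{i+j}{j}E_{i+j}(z)$ we get
\[
\frac{\tau^j}{j!}\varpi_n\le\Big(\frac2{c_0}\Big)^j\binom ni\varpi_i.
\]
By \eqref{binom}, the term in which $\pa_x^\mu$ falls on $Z_i$ has weight at most
\[
\Big(\frac{2\beta}{c_0\kappa}\Big)^j\,w(i,\mu)\,w\big(m,\alpha-\mu+je_0\big),
\]
where the time derivatives are written as $(\kappa\pa_t)^j$. For $\beta_0$ small, the terms with $m\ge1$ thus add up to $C\fn G_0(0)\fn Z$, and those with $m=0$ to $C\beta_0\fn Z$. Finally, \eqref{Ldata} and \eqref{shift} bound the fluid data. Altogether,
\[
\fn Z\lesssim\fn G_0(0)+\big(\beta_0+\fn G_0(0)+\fn Z\big)\fn Z,\qquad\mathcal E_0(0)\lesssim\beta_0\fn Z.
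\]
Together with \eqref{boot}, the same continuity argument bounds $\sup_I\fn G_0+\fn Z$ for a fixed $\beta_0>0$.

\smallskip
\emph{Step 5: conclusion.} Keep only the terms with $n=N$, and let $N'$ be arbitrary. We obtain
\[
\|\pa^\alpha_{t,x}F_N\|_{H^2(\T^3;X_{a_*})}\le C^{N+|\alpha|+1}N^{(1-\ga)N/2}(N+|\alpha|)!.
\]
Since $(N+|\alpha|)!\le2^{N+|\alpha|}N!\,|\alpha|!$ and $H^2\subset L^\infty$, this is \eqref{gevF}. The same computation gives \eqref{gevZ}.
\end{proof}

\section{Estimates on the remainder}\label{sec.7}

In this section $\mu=e^{-a_*|v|^2/2}$ and $\|\cdot\|_*=\|\cdot\|_{k_0,a_*/2}$.

\begin{proposition}\label{prlin}
Let $f$ be real and continuous, with $\|f-M\|_*\lesssim\ep$ on $[0,T]$. For small $\ep$ and continuous real $S$ with $\|\jv^{-\ga}S\|_*<\infty$, the problem
\[
\ep Dg-2Q(f,g)=S,\qquad g(0)=0,
\]
has a unique solution with $\|g\|_*<\infty$, and
\begin{equation}\label{lin}
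\|g\|_*\le\exp\big(C|\log\ep|^{3/2}\big)\,\|\jv^{-\ga}S\|_*.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{legain}, the operator $\mathbf 1_{|v|>R}K+2Q(f-M,\cdot)$ is small relative to $\nu$, while $\mathbf 1_{|v|\le R}K$ is bounded. So existence and uniqueness for fixed $\ep$ follow by iterating Duhamel's formula. It remains to prove \eqref{lin}.

\smallskip
\emph{Step 1: the $L^2$ estimate.} Put $m=M+\ep\mu$, and let $(\cdot,\cdot)_m$ and $|\cdot|_m$ be the inner product and the norm of $L^2(dv/m)$. Then $\ep\mu\le m\lesssim\mu$ and
\begin{equation}\label{Dm}
\frac{|Dm|}{m}\lesssim\jv^3\min\Big\{1,\frac M{\ep\mu}\Big\}\lesssim|\log\ep|^{3/2}.
\end{equation}
Since $M/m=1-\ep\mu/m$, any $J$ with zero moments satisfies
\begin{equation}\label{orth}
|(J,Pg)_m|\lesssim\sqrt\ep\,|\nu^{-1/2}J|_m|g|_m.
\end{equation}

The operator $m^{-1/2}Km^{1/2}$ has the kernel
\[
\mathsf k(\xi,\xi')\Big(\frac{1+\ep(\mu/M)(v')}{1+\ep(\mu/M)(v)}\Big)^{1/2}.
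\]
The ratio in parentheses is at most $\max\{1,(\mu/M)(v')/(\mu/M)(v)\}$. So this kernel is dominated by $\mathsf k_q$ with a fixed $q<1$, and it tends to $\mathsf k$ as $\ep\to0$, locally uniformly in ratio. By \eqref{kq} and Schur's test, the operator tends to $M^{-1/2}KM^{1/2}$ in norm on $L^2_v$. Moreover $\int g^\perp\psi\,dv=0$ and $|\sqrt m-\sqrt M|\le\sqrt{\ep\mu}$, so the projection of $g^\perp/\sqrt m$ onto $\sqrt M\operatorname{span}\psi$ is $O(\sqrt\ep\,|g^\perp|_m)$. Lemma \ref{legrad} and \eqref{orth} now give
\begin{equation}\label{coer}
(Lg,g)_m\ge c|\nu^{1/2}g^\perp|_m^2-C\ep|g|_m^2.
\end{equation}

The Cauchy--Schwarz inequality and the pre-post collisional change of variables give the usual bound $|\nu^{-1/2}Q(h,g)|_\mu\lesssim\|h\|_*|\nu^{1/2}g|_\mu$ in $L^2(dv/\mu)$. Therefore
\[
|\nu^{-1/2}Q(f-M,g)|_m\lesssim\sqrt\ep\,|\nu^{1/2}g|_m\lesssim\sqrt\ep\big(|\nu^{1/2}g^\perp|_m+|g|_m\big).
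\]
By \eqref{orth}, the term $2(Q(f-M,g),g)_m$ is at most $\frac c2|\nu^{1/2}g^\perp|_m^2+C\ep|g|_m^2$. Also $|S|_m\lesssim\ep^{-1/2}\|\jv^{-\ga}S\|_*$. Multiplying the equation by $g/m$ and using \eqref{Dm} and \eqref{coer}, we find
\[
\frac d{dt}\int|g|_m^2dx\le C|\log\ep|^{3/2}\int|g|_m^2dx+C\ep^{-3}\|\jv^{-\ga}S\|_*^2.
\]
Hence $\sup_t\|g\|_{L^2_{x,v}}$ is bounded by the right side of \eqref{lin}.

\smallskip
\emph{Step 2: the $L^\infty$ estimate.} We use the double Duhamel argument of \cite{Guo,GJJ}. Let $W=\jv^{k_0}/\mu$ and $h=Wg$. Then
\[
\ep Dh+\nu h=WKW^{-1}h+W\big(S+2Q(f-M,g)\big).
\]
Since $0<a_*/2<1/(4\theta)$, the kernel of $WKW^{-1}$ satisfies \eqref{kq}. Insert Duhamel's formula into itself once. The terms with at most one factor $K$ are $O(\|\jv^{-\ga}S\|_*+\ep\|h\|_\infty)$.

In the term with two factors $K$, restrict the three velocities to a ball of radius $\Lambda$, truncate the kernels at height $\Lambda$, and restrict the time $t'$ elapsed between the two collisions to $[\ep/\Lambda,\Lambda\ep]$. By \eqref{kq}, the error is at most $\frac14\|h\|_\infty$ for a large fixed $\Lambda$. In the remaining integral, the map from the intermediate velocity to the final position is injective and has Jacobian $t'^3\ge(\ep/\Lambda)^3$. The Cauchy--Schwarz inequality bounds this integral by $C\ep^{-3/2}\sup_t\|g\|_{L^2_{x,v}}$. With Step 1, this proves \eqref{lin}.
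\end{proof}

\section{Proof of main theorems}\label{sec.8}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that the limit superior in \eqref{div} is zero. In particular $\|F_n\|_{k_0,0}\le C^{n+1}(n!)^s$. By continuity there are an interior time $t_*$ and points $x_c,x_h$ with $\theta(t_*,x_c)<\theta(t_*,x_h)$. Choose
\[
\frac1{2\theta(t_*,x_h)}<\bar a<\frac1{2\theta(t_*,x_c)}.
\]
Proposition \ref{prtail} gives \eqref{tail} at $(t_*,x_c)$. Proposition \ref{prdiv} then shows that the limit superior is positive, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The upper bounds follow from \eqref{gevF} and \eqref{CE}. By \eqref{gevF}, $F_n$ is Lipschitz in $(t,x,v)$ and has Gaussian decay, with constants $C^{n+1}(n!)^s$. Interpolation therefore gives an exponent $\vartheta\in(0,1)$, independent of $n$, such that
\begin{equation}\label{interp}
\|F_n\|_{k_0,0}\le\|F_n\|_{L^1}^\vartheta\big(C^{n+1}(n!)^s\big)^{1-\vartheta}.
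\end{equation}
This holds both on $[0,T]\times\T^3\times\R^3$ and at a fixed time. So the lower bound in (i) follows from Theorem \ref{thm1}.

For (ii), solve \eqref{euler} with data $U$ on a short interval around $t=0$, and take the formal solution \eqref{Hdata}. Suppose that the limit superior in (ii) is less than $s$. Let $|\cdot|_{y,a}$ denote the supremum of $\|\cdot\|_{k_0,a}$ over the complex strip $|\operatorname{Im}x|<y$. By \eqref{gevF}, \eqref{interp} and the three lines theorem, there are $y_1,a_1>0$ and $s_1\in(0,s)$ such that
\[
|F_m(0)|_{2y_1,2a_1}\le C(m!)^{s_1}\qquad\text{for all }m.
\]
We show that this smaller growth persists for a short time, in a form that contradicts Proposition \ref{prdiv}.

Fix $n\ge1$, and define Laurent polynomials in $\ep$ by
\[
V_0=\sum_{m\le2n}\ep^mF_m(0),\qquad(j+1)V_{j+1}=-v\cdot\na_xV_j+\frac1\ep\sum_{i\le j}Q(V_i,V_{j-i}).
\]
The formal series $\sum_m\ep^m\pa_t^jF_m(0)/j!$ obey the same recursion. By induction they agree with $V_j$ up to $O(\ep^{2n+1-j})$. So for $j\le n$, the coefficient of $\ep^n$ in $V_j$ is $\pa_t^jF_n(0)/j!$.

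Let $|\ep|=\frac12(2n)^{-s_1}$, and put $z_j=|V_j|_{(2-j/n)y_1,(2-j/n)a_1}$. Then $z_0\le C$. In each step a derivative costs $Cn$, a factor $\jv$ costs $Cn^{1/2}$, and $|\ep|^{-1}\le Cn^{3/2}$. Hence
\[
(j+1)z_{j+1}\le Cn^3\Big(z_j+\sum_{i\le j}z_iz_{j-i}\Big),
\]
and $z_j\le C(Cn^3)^j$ by induction. Cauchy's estimate in $\ep$ gives
\[
\frac1{j!}\|\pa_t^jF_n(0)\|_{k_0,0}\le C^nn^{s_1n+3j},\qquad j\le n.
\]
Fix $\zeta\in(0,1)$ with $s_1+3\zeta<s$. In the Taylor series of $F_n(t)$, use the last bound for $j\le\zeta n$ and \eqref{gevF} for $j>\zeta n$. For small $\tau$ we obtain
\[
\sup_{|t|\le\tau}\|F_n(t)\|_{k_0,0}\le C^nn^{(s_1+3\zeta)n}+C^{n+1}(C\tau)^{\zeta n}(n!)^s,
\]
with $C$ independent of $\tau$. So the limit superior in Proposition \ref{prdiv}, for $t_*=0$, is at most $C(C\tau)^\zeta$. On the other hand, \eqref{gevF} and Proposition \ref{prtail} give \eqref{tail} at a coldest point of $\theta(0,\cdot)$, so Proposition \ref{prdiv} applies with an $\eta_0$ independent of $\tau$. Letting $\tau\to0$ gives a contradiction.
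\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $N=\lfloor c\ep^{-1/s}\rfloor$ with $c$ small, and set
\[
f=f_{\rm in}+\sum_{n=1}^N\ep^nZ_n(t/\ep),\qquad f_{\rm in}=\sum_{n=0}^N\ep^nF_n(t).
\]
Then $f(0)=M(0)$. By Proposition \ref{prgev},
\begin{equation}\label{fbounds}
\|f-M\|_*\lesssim\ep,\qquad\|(f-f_{\rm in})(t)\|_*\lesssim\ep e^{-c_0t/(2\ep)}.
\end{equation}
Let $\mathcal T_lF_m$ be the Taylor polynomial of degree $l$ of $F_m$ at $t=0$, with $\mathcal T_l=0$ for $l<0$. By \eqref{layer},
\begin{align*}
\CR[f]=\CR[f_{\rm in}]&+\ep^{N+1}v\cdot\na_xZ_N-\sum_{i,j\le N<i+j}\ep^{i+j}Q(Z_i,Z_j)\\
&-2\sum_{m=0}^N\sum_{i=1}^N\ep^{m+i}Q\big(F_m-\mathcal T_{N-m-i}F_m,Z_i\big).
\end{align*}
By \eqref{gevF}, a Taylor remainder of order $j$ is at most $C^{m+j+1}(m!)^st^j$, and $t^je^{-c_0t/(2\ep)}\le(C\ep)^jj!$. So each of the $O(N^2)$ terms after the first is bounded by $C(C\ep N^s)^l$ for some $l\ge N+1$. The same is true for the terms of $\CR[f_{\rm in}]$, as in Lemma \ref{letrunc}. For $c$ small we get
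\[
\|\jv^{-\ga}\CR[f]\|_*\lesssim e^{-N/2}.
\]

We look for $F^\ep=f+g$, where
\[
\ep Dg-2Q(f,g)=Q(g,g)-\CR[f],\qquad g(0)=0.
\]
Since $|\log\ep|^{3/2}=o(N)$, Proposition \ref{prlin} and \eqref{bil} show that the associated map is a contraction on the ball $\|g\|_*\le e^{-N/4}$. The resulting solution is nonnegative by Lemma \ref{lepos}(ii). Together with \eqref{fbounds}, this proves \eqref{upper}.

It remains to prove \eqref{lower}. Choose $x_c,x_h$ and
\[
\frac1{2\theta(t,x_h)}<\alpha<\bar a<\frac1{2\theta(t,x_c)}.
\]
By \eqref{gevF} and Proposition \ref{prtail}, the bound \eqref{tail} holds at $(t,x_c)$. Hence, for all $N\le\ell\Phi$, where $\Phi=\ep^{-1/s}$,
\[
\Big|\sum_{n\le N}\ep^nF_n(t,x_c,v)\Big|\le A_1e^{-\bar a|v|^2}\sum_{n\le\ell\Phi}(A_1\ell^s)^n\le e^{C'\Phi-\bar a|v|^2},
\]
with $C'$ depending on $\ell$. Apply Proposition \ref{prhot} to $F^\ep$, with $B\ge B_0$ so large that $(\bar a-\alpha)B\ge C'+1$. At the velocity given by \eqref{hot},
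\[
F^\ep(t,x_c,v)-\sum_{n\le N}\ep^nF_n(t,x_c,v)\ge(1-e^{-\Phi})e^{-\alpha|v|^2}\ge\tfrac12e^{-2\alpha B\Phi}.
\]
This gives \eqref{lower} and completes the proof.
\end{proof}

\end{document}
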